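\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Kb}{\overline{\mathcal{K}}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

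\title[Riemann--Roch congruences in higher genus]{Orbifold Riemann--Roch congruences\\ in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a K-theory class on the moduli stack of stable curves which annihilates every correction term in Kawasaki's Riemann--Roch formula. Using this class and homological stability, we prove divisibility theorems for the ranks of local systems on moduli of curves. They give congruences for the individual components of the moduli of stable maps to $BG$ in every genus $g\geq 3$. They also show that the dimension of a nontrivial unitary representation of the mapping class group is at least exponential in $g$.
\end{abstract}

\maketitle

\section{Introduction}

Quantum K-theory, founded by Givental \cite{Giv} and Lee \cite{Lee}, attaches integers to moduli stacks of stable maps. The Riemann--Roch formula compares these integers with the rational numbers of Gromov--Witten theory. In genus zero the comparison is due to Givental and Tonita \cite{GT} for manifolds and to Tonita and Tseng \cite{TT} for orbifolds; for manifolds in higher genus see \cite{Giv9}. Any such comparison forces congruences, but to extract them one has to control the terms coming from curves with symmetries. The problem is already of interest for the orbifold $BG$, with $G$ a finite group, where little is known about the individual components of the moduli stack. In genus one, W.~Chen \cite{Chen} proved a congruence for the degrees of these components, and used it to establish strong approximation for the Markoff equation at all but finitely many primes.

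Here we prove congruences for these components in every genus $g\ge 3$. They follow from a result about arbitrary local systems, Theorem \ref{main}. In its simplest case it reads as follows. Suppose that the mapping class group of a genus $g$ surface with one boundary circle acts on a vector space of dimension $r$, and that the boundary twist acts as a scalar of order $e$. Then
\begin{equation}\label{intro}
e^{g-1}\ \text{ divides }\ a_g\, r,\qquad\text{and}\qquad e^{\lfloor g/3\rfloor}\ \text{ divides }\ r,
\end{equation}
where $a_g$ is an explicit positive integer depending only on $g$. In Section \ref{sec:app} we draw the following consequences.
\begin{itemize}
\item The degree of every component of $\Kb_{g,n}(BG)$ that parametrizes connected covers satisfies congruences of the form \eqref{intro}, where $e$ is the order of a local monodromy modulo the center of $G$ (Corollary \ref{hurwitz}).
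\item Put $k=\lfloor (g-1)/3\rfloor$. In every representation of the mapping class group of dimension less than $4^k/(k+1)$, over any field, nonseparating Dehn twists are unipotent. Every unitary representation in this range is trivial (Corollary \ref{unitary}).
\item The mapping class group fixes no nontrivial unitary local system of rank less than $2^k$ on a closed surface of genus $g$ (Corollary \ref{fixed}).
\end{itemize}

It has long been known that the eigenvalues of Dehn twists are roots of unity; see \cite{Vafa} for conformal field theories and \cite{AS} in general. For the dimension of a nontrivial unitary representation, the earlier lower bounds known to us are linear in $g$. They come from the classification of linear representations of small dimension \cite{FH,Kor,KSZZ}, which reaches dimension $4g-4$. An exponential bound was known for permutation representations \cite{BGP}. Landesman and Litt \cite{LL} study the wider class of local systems with finite mapping class group orbit, in rank less than $\sqrt{g+1}$.

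The main ingredient for the first half of \eqref{intro} is a combination $\xi_g$ of Adams operations of the Hodge bundle, constructed in Section \ref{sec:xi}. After tensoring with $\xi_g$, every true Euler characteristic on $\Mb_{g,n}$ equals the fake one in the sense of \cite{GT}, and is a multiple of an integral against $\lambda_g\lambda_{g-1}$. The second half rests on the observation of B\"odigheimer and Tillmann \cite{BT} that a marked point contributes a factor $\CP^\infty$ to the stable homology. The proofs occupy Section \ref{sec:proof}.

We state the limits of these results. They concern the target $BG$; we do not extend the description of the Lagrangian cone in \cite{TT} to higher genus. Our method says nothing in genus one, so it does not recover the theorem of \cite{Chen}. We show that the least dimension of a nontrivial unitary representation grows exponentially, but we do not determine the rate.

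\section{Preliminaries}

Stacks are over $\C$. Cohomology has rational coefficients, and homology has integer coefficients. Throughout, $g\geq 3$.

\subsection{Mapping class groups and maps to $BG$}\label{sec:mcg}

Let $L_1,\dots,L_n$ be the cotangent line bundles on $\Mb_{g,n}$, let $\E$ be the Hodge bundle, and put $L_0=\det\E$. We write $\lambda_j=c_j(\E)$ and $\psi_i=c_1(L_i)$, so that $\psi_0=\lambda_1$.

The open stack $\M_{g,n}$ is a classifying space for the mapping class group $\Gamma_{g,n}$ of a surface with $n$ marked points. We put $\Gamma_g=\Gamma_{g,0}$. The $(\C^*)^n$-bundle over $\M_{g,n}$ associated with $L_1,\dots,L_n$ is a classifying space for the mapping class group $\Gamma_g^n$ of a surface with $n$ boundary circles. These groups are perfect, and are generated by finitely many Dehn twists about nonseparating curves \cite{FM}.

Let $P\to\M_{g,n}$ be the $(\C^*)^{n+1}$-bundle associated with $L_0,\dots,L_n$, and let $\tG_g^n=\pi_1(P)$. The positive loops in the fibers define central elements $\tau_0,\dots,\tau_n$. We have $\tG_g^n/\langle\tau_0\rangle=\Gamma_g^n$, and in this quotient $\tau_1,\dots,\tau_n$ become the boundary twists, all with the same handedness.

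\begin{definition}
A nonzero finite-dimensional representation of $\tG_g^n$ has \emph{type} $(\zeta_0,\dots,\zeta_n)$ if each $\tau_i$ acts as the scalar $\zeta_i$.
\end{definition}

The group $H^1(\M_{g,n})$ vanishes, and $\psi_0,\dots,\psi_n$ are linearly independent in $H^2(\M_{g,n})$ \cite{AC}. Hence $H^1(P)=0$ and $\tG_g^n$ has finite abelianization. Taking determinants, we see that the $\zeta_i$ are always roots of unity.

For a finite group $G$, the stack $\Kb_{g,n}(BG)$ of orbifold stable maps parametrizes admissible $G$-covers \cite{ACV}. Its components with connected covering curve correspond to the orbits $O$ of $\Gamma_{g,n}$ on the set of conjugacy classes of surjections from the fundamental group of the $n$-punctured surface onto $G$. Such a component has degree $|O|/|Z(G)|$ over $\Mb_{g,n}$, where $Z(G)$ is the center. Its descendant integrals are this degree times those of $\Mb_{g,n}$.

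\subsection{Kawasaki's formula}

Let $\mathcal Y$ be a smooth projective Deligne--Mumford stack and $Z$ a component of its inertia stack. The restriction to $Z$ of a vector bundle $F$ splits into eigenbundles $F_\zeta$ for the tautological automorphism. Setting $\Tr F=\sum_\zeta\zeta F_\zeta$ defines a ring homomorphism on K-theory. For $F\in K^0(\mathcal Y)$ one has \cite{Kaw,Toen}
\begin{equation}\label{KRR}
\chi(\mathcal Y,F)=\sum_Z\int_Z\frac{\ch(\Tr F)\,\Td(T_Z)}{\ch(\Tr\Lambda^\bullet N_Z^\vee)}.
\end{equation}
Here $\Lambda^\bullet N_Z^\vee$ is the K-theoretic Euler class of the normal bundle, and the integrals are taken over stacks. The identity component contributes the \emph{fake} Euler characteristic $\int_{\mathcal Y}\ch(F)\Td(T_{\mathcal Y})$.

\subsection{Hodge integrals}

Let $n\geq1$, and let $B_{2g}$ be the Bernoulli number. We need the formulas
\begin{equation}\label{cg}
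c_g:=\int_{\Mb_{g,1}}\psi_1^{g-1}\lambda_g\lambda_{g-1}=\frac{|B_{2g}|}{2^{2g-1}\,(2g-1)!!\;2g},
\end{equation}
\begin{equation}\label{faber}
\int_{\Mb_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\lambda_g\lambda_{g-1}
=\frac{(2g+n-3)!\,(2g-1)!!}{(2g-1)!\,\prod_i(2k_i-1)!!}\;c_g ,
\end{equation}
where $k_i\ge1$ and $\sum k_i=g-2+n$; see \cite{Faber,GP,LX}. By the string equation, \eqref{faber} also holds for $n=2$ and $k_1=0$, with $(-1)!!=1$.

The next fact is standard.

\begin{lemma}\label{boundary}
If $\alpha\in H^*(\Mb_{g,n})$ restricts to zero on $\M_{g,n}$, then $\alpha\,\psi_2\cdots\psi_n\,\lambda_g\lambda_{g-1}=0$.
\end{lemma}

\begin{proof}
By \cite[8.2.8]{Del3}, $\alpha$ is a sum of pushforwards along the gluing maps of the boundary divisors. So it is enough to show that $\psi_2\cdots\psi_n\lambda_g\lambda_{g-1}$ pulls back to zero under each of these maps.

For a nonseparating node, $\E$ has a trivial quotient, so $\lambda_g$ pulls back to zero. For a node separating genera $h$ and $g-h$ with $0<h<g$, both terms in the pullback of $\lambda_g\lambda_{g-1}$ contain the square of a top Hodge class. This square is zero by Mumford's relation $c(\E)c(\E^\vee)=1$ \cite{Mum}. Finally, a rational tail with $s$ marked points carries at least $s-1$ of the points $2,\dots,n$, and its moduli space has dimension $s-2$.
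\end{proof}

\subsection{Homological stability}\label{sec:stab}

We use two instances of Harer's stability theorem, with the range due to Boldsen and Randal-Williams \cite[Theorems 1.1 and 1.2]{Wahl}.
\begin{enumerate}
\item The map $\Gamma_g^n\to\Gamma_g$ that caps the boundary circles induces an isomorphism on $H_i$ for $i\le 2g/3$.
\item The inclusion of a subsurface induces a surjection $H_2(\Gamma_3^1)\to H_2(\Gamma_g^1)$.
\end{enumerate}

\section{True and fake Euler characteristics}\label{sec:xi}

In this section we construct a class which removes all terms of \eqref{KRR} on $\Mb_{g,n}$ except the fake one. Let $\Phi_d$ be the $d$-th cyclotomic polynomial, of degree $\varphi(d)$. Put
\[
f(x)=(x-1)^{2g-1}\prod_{d\ge2}\Phi_d(x)^{\lfloor 2g/\varphi(d)\rfloor}=\sum_{j\ge0} f_jx^j\in\Z[x].
\]
Write $\Psi^j$ for the Adams operations, with $\Psi^0$ the rank.

\begin{definition}
$\xi_g=\sum_j f_j\,\Psi^j(\E)\in K^0(\Mb_{g,n})$.
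\end{definition}

For $d\geq2$, the value $\Phi_d(1)$ is $p$ if $d$ is a power of a prime $p$, and is $1$ otherwise. Hence $f(e^y)=N_g\,y^{2g-1}+O(y^{2g})$, where
\[
N_g=\prod_{p}p^{\,\sum_{i\ge0}\left\lfloor 2g/(p^i(p-1))\right\rfloor}.
\]
This is Minkowski's bound for the orders of finite subgroups of $GL_{2g}(\Q)$. Related numbers occur in the study of the top Hodge class in \cite{EvdG}.

\begin{theorem}\label{nocorr}
For every $F\in K^0(\Mb_{g,n})$,
\[
\chi(\Mb_{g,n},F\otimes\xi_g)=(-1)^{g-1}N_g\int_{\Mb_{g,n}}\ch(F)\,\Td(T_{\Mb_{g,n}})\,\lambda_g\lambda_{g-1}.
\]
\end{theorem}

We first prove two lemmas. For a vector bundle $A$, let $p_j(A)=j!\ch_j(A)$ be the sum of the $j$-th powers of its Chern roots.

\begin{lemma}\label{power}
Let $A$ and $B$ be bundles of ranks $a\geq1$ and $b$ with $c(A)c(B)=1$. Then $p_j(A)=0$ for $j\ge a+b$. Moreover $p_{2g-1}(\E)=(-1)^{g-1}\lambda_g\lambda_{g-1}$.
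\end{lemma}

\begin{proof}
In terms of Chern polynomials,
\[
\sum_{j\ge1}(-1)^{j-1}p_j(A)\,t^{j-1}=\frac{c_t'(A)}{c_t(A)}=c_t'(A)\,c_t(B).
\]
The right side has degree at most $a+b-1$. Its coefficient in that degree is $a\,c_a(A)c_b(B)=0$. This proves the first claim. For $A=\E$ and $B=\E^\vee$, the coefficient of $t^{2g-2}$ is
\[
(-1)^{g-1}g\,\lambda_g\lambda_{g-1}+(-1)^g(g-1)\lambda_{g-1}\lambda_g=(-1)^{g-1}\lambda_g\lambda_{g-1}.\qedhere
\]
\end{proof}

Part (1) of the next lemma is the equivariant form of Mumford's relation; compare \cite{BrGP}.

\begin{lemma}\label{eigen}
Let $Z$ be a component of the inertia stack of $\Mb_{g,n}$, with tautological automorphism $\sigma$. Let $\zeta$ be a root of unity of order $d$, and let $a$ and $b$ be the ranks of the eigenbundles $\E_\zeta$ and $\E_{\zeta^{-1}}$ on $Z$. Then:
\begin{enumerate}
\item $c(\E_\zeta)\,c((\E_{\zeta^{-1}})^\vee)=1$ in $H^*(Z)$;
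\item $a+b\le 2g/\varphi(d)$;
\item if $\zeta=1$ and $\sigma\neq1$, then $a+b\le 2g-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may pull back to a smooth projective variety $S$ mapping onto $Z$, since this is injective on cohomology. Choose $S$ so that the nodes of the generic fiber, with their two branches, are given by sections, and so that further nodes appear only over a normal crossings divisor. Normalizing along these sections gives a generically smooth family of possibly disconnected nodal curves, with an action of $\sigma$. Let $\E'$ be its Hodge bundle. Residues at the sections identify $\E/\E'$ with a constant representation of $\sigma$. So it suffices to prove (1) for $\E'$.

The first cohomology of the smooth fibers is a local system with unipotent monodromy around the divisor. Its canonical extension $\mathcal H$ is an extension of $(\E')^\vee$ by $\E'$. Since $\sigma$ acts on the local system, $\mathcal H_\zeta$ is itself the canonical extension of a local system with unipotent local monodromy. Its rational Chern classes therefore vanish \cite[Appendix B]{EV}. As $\mathcal H_\zeta$ is an extension of $(\E'_{\zeta^{-1}})^\vee$ by $\E'_\zeta$, this proves (1).

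(2) Take a curve $C$ in $Z$, with normalization $\widetilde C$ and dual graph $\Delta$. Then $a+b$ is the multiplicity of $\zeta$ in
\[
H^0(C,\omega_C)\oplus H^0(C,\omega_C)^\vee\cong H^1(\widetilde C,\C)\oplus H_1(\Delta,\C)\oplus H^1(\Delta,\C).
\]
This representation of $\sigma$ has dimension $2g$ and is defined over $\Q$. So all $\varphi(d)$ primitive $d$-th roots of unity have the same multiplicity.

(3) The forgetful map to $\Mb_g$ is representable, so $\sigma$ acts nontrivially on the unpointed stabilization of $C$. By \cite[Theorem 1.13]{DM} it acts nontrivially on the generalized Jacobian, and hence on its Lie algebra $H^0(C,\omega_C)^\vee$. Thus $a=b\le g-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nocorr}]
On a component $Z$ of the inertia stack,
\[
\ch(\Tr\xi_g)=\sum_\zeta\ \sum_{y}f(\zeta e^y),
\]
where $y$ runs over the Chern roots of $\E_\zeta$. If $f$ vanishes to order $\nu$ at $\zeta$, the inner sum is a linear combination of the classes $p_j(\E_\zeta)$ with $j\ge\nu$.

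Suppose that $\sigma\ne1$ and $\E_\zeta\neq0$. Parts (2) and (3) of Lemma \ref{eigen} give $\nu\ge a+b$. By part (1) and Lemma \ref{power}, the inner sum is zero. Since $\Tr$ is multiplicative, only the identity component contributes to \eqref{KRR} for $F\otimes\xi_g$. On that component, Lemma \ref{power} gives
\[
\ch(\xi_g)=N_g\,p_{2g-1}(\E)=(-1)^{g-1}N_g\,\lambda_g\lambda_{g-1}.\qedhere
\]
\end{proof}

\begin{remark}
The class $\xi_g$ can be pulled back to $\Kb_{g,n}(\mathcal X,d)$ for any orbifold target $\mathcal X$. By the proof above, $\ch(\Tr\xi_g)$ then vanishes on every component of the inertia stack whose symmetry acts nontrivially on the stabilized coarse curve.
\end{remark}

\section{The main theorem}

\subsection{Statement}

\begin{theorem}\label{main}
Let $g\ge3$ and $n\ge1$. Let $V$ be a complex representation of $\tG_g^n$ of dimension $r$ and type $(\zeta_0,\dots,\zeta_n)$. Write $\zeta_i=\exp(2\pi\ii\,\theta_i)$ with $\theta_i\in\Q$. Then:
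\begin{enumerate}
\item $\displaystyle r\,N_g\int_{\Mb_{g,n}}\Bigl(\sum_{i=0}^n\theta_i\psi_i\Bigr)^{g-1}\psi_2\cdots\psi_n\,\lambda_g\lambda_{g-1}$ is an integer;
\item $\displaystyle r\binom{\theta_i+k}{k}$ is an integer for $1\le i\le n$ and $0\le k\le g/3$.
\end{enumerate}
\end{theorem}

To make these conditions explicit, put
\[
a_g=N_g\,c_g,\qquad a_{g,n}=\frac{(2g+n-3)!}{(2g-2)!}\,a_g,\qquad
e^{[k]}=e^k\prod_{p\mid e}p^{v_p(k!)},
\]
where $v_p$ is the $p$-adic valuation. Part (1) for the trivial representation, with $n=1$, $\theta_0=0$ and $\theta_1=1$, shows that $a_g$ is an integer. For example $a_3=24$ and $a_4=432$. By \eqref{cg}, a prime factor of $a_g$ is at most $2g+1$ or divides the numerator of $B_{2g}$.

\begin{corollary}\label{explicit}
Let $V$ be a representation of $\tG_g^n$ over any field, of dimension $r$ and type $(\zeta_0,\dots,\zeta_n)$. Let $e$ be the order of $\zeta_1$.
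\begin{enumerate}
\item[(a)] If $\zeta_i=1$ for all $i\ne1$, then $e^{g-1}$ divides $a_{g,n}\,r$.
\item[(b)] If $n=2$, $\zeta_0=1$ and $\zeta_1=\zeta_2$, then $e^{g-1}$ divides $4^{g-1}a_g\,r$.
\item[(c)] In all cases, $e^{[\lfloor g/3\rfloor]}$ divides $r$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition \ref{fields} we may work over $\C$. The number $\theta_1$ has denominator $e$.

For (a), take $\theta_i=0$ for $i\ne1$. By \eqref{faber}, the integer in Theorem \ref{main}(1) is $r\,\theta_1^{g-1}a_{g,n}$.

For (b), take $\theta_0=0$ and $\theta_2=\theta_1$. By \eqref{faber},
\begin{align*}
\int_{\Mb_{g,2}}(\psi_1+\psi_2)^{g-1}\psi_2\,\lambda_g\lambda_{g-1}
&=c_g\sum_{a+b=g-1}\frac{(g-1)!\,(2g-1)!!}{a!\,(2a-1)!!\;b!\,(2b+1)!!}\\
&=c_g\sum_{a=0}^{g-1}\binom{2g-1}{2a}=4^{g-1}c_g .
\end{align*}

For (c), let $p$ be a prime factor of $e$. The number $(\theta_1+1)\cdots(\theta_1+k)/k!$ has $p$-adic valuation $-k\,v_p(e)-v_p(k!)$. Now apply Theorem \ref{main}(2).
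\end{proof}

\subsection{Applications}\label{sec:app}

We begin with the components of $\Kb_{g,n}(BG)$.

\begin{corollary}\label{hurwitz}
Let $G$ be a finite group, $n\geq1$, and let $O$ be an orbit of $\Gamma_{g,n}$ as in Section \ref{sec:mcg}. Let $c\in G$ represent the monodromy around the first marked point. Let $e$ be the order of $c$ in $G/Z(G)$, and put $m=[C_G(c):\langle c\rangle Z(G)]$. Then
\[
e^{g-1}\ \text{ divides }\ a_{g,n}\,m\,|O|,\qquad\text{and}\qquad
e^{[\lfloor g/3\rfloor]}\ \text{ divides }\ m\,|O|.
\]
\end{corollary}

\begin{proof}
Let $\pi$ be the fundamental group of the surface with $n$ boundary circles, based on the first circle $\delta$. The group $\Gamma_g^n$ acts on $\pi$ and fixes $\delta$. The twist $\tau_1$ acts as conjugation by $\delta^{\pm1}$, and $\tau_2,\dots,\tau_n$ act trivially.

Let $\widetilde O$ be the set of surjections $\rho:\pi\to G$ with $\rho(\delta)=c$ whose conjugacy class lies in $O$. The group $C_G(c)/Z(G)$ acts freely on $\widetilde O$ with quotient $O$. Hence $|\widetilde O|=e\,m\,|O|$, and all cycles of $\tau_1$ on $\widetilde O$ have length $e$. For a primitive $e$-th root of unity $\zeta$, the $\zeta$-eigenspace of $\tau_1$ in $\C[\widetilde O]$ is therefore a representation of dimension $m|O|$ and type $(1,\zeta,1,\dots,1)$. Apply Corollary \ref{explicit}(a) and (c).
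\end{proof}

For example, let $G=PSL_2(\F_p)$ with $p\geq5$, and let $c\neq1$ be unipotent. Then $e=p$ and $m=1$. If $p$ does not divide $a_{g,n}$, the cardinality of every such orbit is divisible by $p^{g-1}$.

Next we consider arbitrary representations, with no assumption on the type.

\begin{corollary}\label{twist}
Let $g\ge4$ and $n\ge0$. Let $V$ be a finite-dimensional representation of $\Gamma_g^n$ over an algebraically closed field. Let $\zeta$ be an eigenvalue of a nonseparating Dehn twist $T$, with algebraic multiplicity $m$. Then $\zeta$ has finite order $e$, and
\[
e^{[\lfloor (g-1)/3\rfloor]}\ \text{ divides }\ m .
\]
If $n=0$, then also $e^{g-2}$ divides $4^{g-2}a_{g-1}\,m$.
\end{corollary}

\begin{proof}
The curve of $T$ is a boundary circle of a subsurface of genus $g-1$ with two boundary circles. This gives a homomorphism $\Gamma_{g-1}^2\to\Gamma_g^n$ sending $\tau_1$ to $T$, after replacing $T$ by its inverse if necessary. If $n=0$, it also sends $\tau_2$ to $T$. The generalized $\zeta$-eigenspace of $T$ is a representation of $\Gamma_{g-1}^2$ of dimension $m$. By Schur's lemma each composition factor has a type $(1,\zeta,\zeta')$, with $\zeta'=\zeta$ if $n=0$. Apply Corollary \ref{explicit}(c) and (b) to each factor and add the dimensions.
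\end{proof}

The exponent $g-2$ is within one of the best possible. Indeed, for an odd prime $p$, the Weil representation of $Sp_{2g}(\F_p)$ has a summand of dimension $(p^g-1)/2$. In this summand every nontrivial eigenvalue of a transvection has order $p$ and multiplicity $p^{g-1}$.

\begin{corollary}\label{unitary}
Let $g\ge4$, $n\ge0$ and $k=\lfloor(g-1)/3\rfloor$. In a representation of $\Gamma_g^n$ or $\Gamma_{g,n}$ over any field, of dimension less than $4^k/(k+1)$, every nonseparating Dehn twist is unipotent. In particular, every unitary representation in this range is trivial.
\end{corollary}

\begin{proof}
The group $\Gamma_{g,n}$ is a quotient of $\Gamma_g^n$. By Corollary \ref{twist}, it suffices to show that $p^{[k]}\ge 4^k/(k+1)$ for every prime $p$. This is clear for $p\ge5$. Let $s_p(k)$ be the digit sum of $k$ in base $p$. Legendre's formula gives
\[
2^{[k]}=4^k/2^{s_2(k)},\qquad 3^{[k]}=3^{3k/2}/3^{s_3(k)/2}.
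\]
Both denominators are at most $k+1$, and $3^{3/2}>4$. For the last claim, a unipotent unitary matrix is the identity, and nonseparating twists generate the group.
\end{proof}

Together with the Weil representation for $p=3$, this places the least dimension of a nontrivial unitary representation of $\Gamma_g$ between $4^k/(k+1)$ and $(3^g-1)/2$.

\begin{corollary}\label{fixed}
Let $g\ge4$, $k=\lfloor(g-1)/3\rfloor$ and $r<2^k$. Every homomorphism $\Gamma_g^1\to PU(r)$ is trivial. If $\Sigma$ is a closed surface of genus $g$ and the conjugacy class of $\rho:\pi_1(\Sigma)\to U(r)$ is fixed by $\Gamma_g$, then $\rho$ is trivial.
\end{corollary}

\begin{proof}
Since $2^k\le4^k/(k+1)$, the first claim follows from Corollary \ref{unitary} once the homomorphism lifts to $U(r)$. The obstruction is a character of $H_2(\Gamma_g^1)$. Suppose that it is nontrivial.

Choose $k$ disjoint subsurfaces of genus $3$, each with one boundary circle. By Section \ref{sec:stab}(2), the induced central extensions of the $k$ copies of $\Gamma_3^1$ by $U(1)$ are all nonsplit. They act on $\C^r$, and these actions commute: commutators between two copies define a bicharacter, and $\Gamma_3^1$ is perfect. An irreducible summand of $\C^r$ is thus a tensor product of $k$ irreducible representations, one for each extension. A factor of dimension one would split its extension. Hence $r\ge2^k$, a contradiction.

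For the second claim, $\Gamma_g$ permutes the isomorphism classes of the irreducible summands of $\rho$. This permutation representation is trivial by Corollary \ref{unitary}, so we may assume that $\rho$ is irreducible. By Schur's lemma, the projectivization of $\rho$ extends from the point-pushing subgroup $\pi_1(\Sigma)$ to $\Gamma_{g,1}$. By the first claim it is trivial. So $\rho$ is a character of $H_1(\Sigma)$ invariant under $Sp_{2g}(\Z)$, and such a character is trivial.
\end{proof}

Finally, a modular fusion category with simple objects $X_1,\dots,X_n$ has a space of conformal blocks in genus $g$. If nonzero, this is a representation of $\tG_g^n$ in which $\tau_0$ acts as a scalar and $\tau_i$ acts as the twist of $X_i$, up to inversion \cite[Chapters 5 and 6]{BK}. Corollary \ref{explicit}(c) gives the following.

\begin{corollary}
If the twist of one of the $X_i$ has order $e$, then the dimension of the space of conformal blocks is divisible by $e^{[\lfloor g/3\rfloor]}$.
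\end{corollary}

\begin{remark}
The slope $1/3$ in Theorem \ref{main}(2) is optimal. For $SU(2)$ at level one, with two copies of the nontrivial object, the dimension is $2^g$ and $e=4$. Since $4^{[k]}=2^{3k-s_2(k)}$, the conclusion of Theorem \ref{main}(2) fails as soon as $3k-s_2(k)>g$.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Put $D=\sum_{i=0}^n\theta_i\psi_i$.

\subsection{A projectively flat bundle}

For conformal blocks, the following formula is the starting point of \cite{MOPPZ}.

\begin{lemma}\label{bundle}
There is an algebraic vector bundle $\V$ on $\M_{g,n}$ with $\ch(\V)=r\exp(D)$ in $H^*(\M_{g,n})$.
\end{lemma}

\begin{proof}
Write $\theta_i=b_i/e$ with a common denominator $e$. Let $\mathcal G\to\M_{g,n}$ be the $\mu_e^{n+1}$-gerbe of $e$-th roots of $L_0,\dots,L_n$, with universal roots $\widetilde L_0,\dots,\widetilde L_n$. The $(\C^*)^{n+1}$-bundle over $\mathcal G$ associated with the $\widetilde L_i$ is $P$. Hence
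\[
\pi_1(\mathcal G)=\tG_g^n/\langle\tau_0^e,\dots,\tau_n^e\rangle,
\]
and $\tau_i$ generates the $i$-th factor $\mu_e$.

Thus $V$ defines a flat bundle on $\mathcal G$. It is algebraic by the Riemann--Hilbert correspondence \cite{Del}, which is compatible with \'etale descent, and its Chern character is $r$. Either this bundle or its dual, according to conventions, has weight $-b_i$ for the $i$-th factor $\mu_e$, for all $i$. The tensor product of that bundle with $\bigotimes_i\widetilde L_i^{\,b_i}$ descends to a bundle $\V$ on $\M_{g,n}$. Since $c_1(\widetilde L_i)=\psi_i/e$, and the gerbe does not change rational cohomology, $\ch(\V)=r\exp(D)$.
\end{proof}

\subsection{Euler characteristics on $\Mb_{g,n}$}

We prove part (1). Extend $\V$ to a coherent sheaf on $\Mb_{g,n}$. This stack is smooth and has the resolution property, so the sheaf defines a class $\overline\V\in K^0(\Mb_{g,n})$. Put $\eta=\prod_{i=2}^n(L_i-1)$, and consider the integers
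\[
u(j)=\chi\bigl(\Mb_{g,n},\ \Psi^j(\overline\V)\otimes\eta\otimes\xi_g\bigr),\qquad j=0,1,2,\dots
\]
The class $\ch(\Psi^j\overline\V)-r\exp(jD)$ restricts to zero on $\M_{g,n}$. The class $\ch(\eta)$ is $\psi_2\cdots\psi_n$ times a class with constant term $1$. So Theorem \ref{nocorr} and Lemma \ref{boundary} give
\[
u(j)=(-1)^{g-1}\,r\,N_g\int_{\Mb_{g,n}}\exp(jD)\,\ch(\eta)\,\Td(T_{\Mb_{g,n}})\,\lambda_g\lambda_{g-1}.
\]
The class $\psi_2\cdots\psi_n\lambda_g\lambda_{g-1}$ has complex degree $2g-2+n$, and $\dim\Mb_{g,n}=3g-3+n$. Hence $u$ is a polynomial in $j$ of degree at most $g-1$, and its $(g-1)$-st finite difference is
\[
(-1)^{g-1}\,r\,N_g\int_{\Mb_{g,n}}D^{g-1}\,\psi_2\cdots\psi_n\,\lambda_g\lambda_{g-1}.
\]
A finite difference of a sequence of integers is an integer. This proves (1).

\subsection{Projective spaces in the stable range}

We prove part (2). Let $X=B\Gamma_{g,n}$ be the homotopy type of $\M_{g,n}$, and regard $\V$ as a topological vector bundle on $X$. The forgetful map and the bundles $L_1,\dots,L_n$ define a map
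\[
h:X\longrightarrow Y:=B\Gamma_g\times(\CP^\infty)^n
\]
over $(\CP^\infty)^n$. On homotopy fibers it is the capping map $B\Gamma_g^n\to B\Gamma_g$. By Section \ref{sec:stab}(1) and the relative Serre spectral sequence, the relative homology of $h$ vanishes in degrees at most $2g/3$; this is the argument of \cite{BT}. By the Atiyah--Hirzebruch spectral sequence, the relative complex bordism groups of $h$ vanish in the same range. Since $2k\le2g/3$, the map
\[
h_*:MU_{2k}(X)\longrightarrow MU_{2k}(Y)
\]
is surjective.

Map $\CP^k$ to $Y$ by the linear embedding into the $i$-th factor $\CP^\infty$ and by constant maps to all other factors. There is then a closed stably complex $2k$-manifold $B$, with a map to $X$, which is bordant to $\CP^k$ over $Y$. By the integrality theorem for stably complex manifolds \cite{AH},
\[
\int_B\ch(\V)\,\Td(B)=r\int_B\exp(D)\,\Td(B)
\]
is an integer. The class $D$ is pulled back from $Y$, so the right side depends only on the bordism class over $Y$. On $\CP^k$ the class $D$ becomes $\theta_ix$, where $x$ is the hyperplane class. Our integer therefore equals
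\[
r\int_{\CP^k}e^{\theta_ix}\,\Td(\CP^k)=r\binom{\theta_i+k}{k}.
\]
The last identity holds because both sides are polynomials in $\theta_i$ which agree at the integers. This completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Other fields of coefficients}

This appendix contains the reduction to complex coefficients used in Corollary \ref{explicit}.

\begin{proposition}\label{fields}
Let $V$ be a representation of $\tG_g^n$ of type $(\zeta_0,\dots,\zeta_n)$ over any field. Let $A$ be the finite cyclic group generated by the $\zeta_i$. There is an embedding $\iota:A\to\C^*$ such that $\dim V$ is an integer combination of dimensions of complex representations of type $(\iota\zeta_0,\dots,\iota\zeta_n)$.
\end{proposition}

\begin{proof}
The group is finitely generated, so $V$ is defined over a finitely generated subring $R$ of the field. In characteristic zero, $R$ embeds in $\C$ and we are done.

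In characteristic $\ell>0$, reduce modulo a maximal ideal of $R$. The residue field is finite, and the finite field $\F_\ell(A)\subset R$ injects into it. So we may assume that the image $Q$ of the representation is finite. It contains $A$ as a central subgroup of scalars, of order prime to $\ell$.

Let $\beta$ be the Brauer character of $V$. For $z\in A$ and an $\ell$-regular element $x\in Q$ we have $\beta(zx)=\iota(z)\beta(x)$, where $\iota$ is the lift of roots of unity used to define $\beta$. The decomposition homomorphism is surjective \cite[\S16.1]{Serre}. Hence $\beta=\sum_\chi n_\chi\chi$ on $\ell$-regular elements, where $n_\chi\in\Z$ and $\chi$ runs over the irreducible complex characters of $Q$. Evaluate this identity at $z\in A$, multiply by $\iota(z)^{-1}$, and average over $A$. We obtain $\dim V=\sum n_\chi\chi(1)$, where the sum is over those $\chi$ in which $A$ acts through $\iota$.
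\end{proof}

\end{document}
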